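\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{pro}[teo]{Proposition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{prob}{Problem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\V}{\mathcal{V}}

\begin{document}

\title[Failure of localized $C^r$-closing]{On the failure of localized $C^r$-closing for flows with hyperbolic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
For every $r>1$, the Localized $C^r$ Closing Lemma is false for flows with hyperbolic singularities on every closed $3$-manifold. In high dimension there is a Kupka--Smale flow with a recurrent point that no $C^r$-small perturbation can close without changing the eigenvalues of one singularity. A change of size $\Delta$ can only close it with period at least $e^{c/\Delta}$.
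\end{abstract}

\section{Introduction}

We are concerned with the following question and with its local form.

\begin{prob}[$C^r$ Closing Lemma]\label{prob1}
Given $r\ge2$ and a non-wandering point $p$ of a $C^r$ vector field $X$ on a closed manifold, is $X$ a $C^r$-limit of vector fields for which $p$ is periodic?
\end{prob}

\begin{prob}[Localized $C^r$ Closing Lemma]\label{prob2}
In the same setting, let $V$ be a neighborhood of $p$. Can a periodic trajectory meeting $V$ be created by an arbitrarily $C^r$-small perturbation supported in $V$?
\end{prob}

Pugh \cite{Pu} proved the Closing Lemma for $r=1$. His perturbation is supported near a compact arc of a regular trajectory, so it leaves the singularities untouched. In higher smoothness, the known positive answers need additional structure; see the survey \cite{AZ}. Irie \cite{Ir} and Asaoka--Irie \cite{AI} obtained local $C^\infty$-closing for Reeb flows in dimension three and for Hamiltonian diffeomorphisms of surfaces. Gan and Shi \cite{GS} treated partially hyperbolic diffeomorphisms with one-dimensional center. Gutierrez and Pires \cite{GP} answered Problem \ref{prob2} affirmatively for surface flows with hyperbolic singularities, at quasiminimal sets where the Poincar\'e Map contracts.

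In the negative direction, Herman \cite{He} gave counterexamples among Hamiltonian flows, and Carroll \cite{Ca} showed that twist perturbations may fail to close a flow on the torus. The closest earlier result is due to Gutierrez \cite{Gu}, who answered Problem \ref{prob2} negatively on the torus. His construction relies on a degenerate singularity. It leaves open whether local closing is possible when the singularities are hyperbolic, as in \cite{GP}, and in particular whether it is possible for Kupka--Smale flows.

We show that it is not. Theorem A gives a counterexample with hyperbolic singularities in dimension three. Theorem B gives a Kupka--Smale counterexample in high dimension. There the perturbation may have any support, and is subject only to finitely many equations on the eigenvalues of one singularity. Theorem B also says that arbitrary perturbations of size $\varepsilon$ cannot close the recurrent point with period less than $e^{c/\varepsilon}$. Both results hold in class $C^{1+\alpha}$ for any prescribed $\alpha>0$, and hence for all $r\ge2$, including $r=\infty$.

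These theorems fall short of settling Problem \ref{prob1}, because a perturbation is allowed to change eigenvalues. They also say nothing about flows on surfaces.

Our examples resemble Cherry flows \cite{MSMM} and the attractors that appear near a pair of homoclinic loops \cite{GGT}. The return map has one discontinuity and Fibonacci combinatorics. Ordinarily its renormalization has an unstable direction, and a perturbation in that direction closes a trajectory. From dimension three on, however, the passage near the singularities need not be monotone. We design this passage so that the effects of a perturbation at successive returns cancel, and the renormalization becomes \emph{attracting}. We borrow two ideas from the theory of period doubling. The first is to build a self-similar map from prescribed scaling data \cite{CMMT}. The second is to view the derivative of renormalization as a transfer operator \cite{JMS}.

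\section{Statement of the results}

Let $M$ be a closed connected smooth manifold. For $0<\alpha\le1$, let $\X^{1+\alpha}(M)$ be the space of $C^1$ vector fields with $\alpha$-H\"older derivative. A neighborhood of a smooth field in this space contains a $C^r$-neighborhood of it for every $r\ge2$. We write $\X^\infty_H(M)$ for the set of smooth vector fields all of whose singularities are hyperbolic. A trajectory is \emph{non-trivial recurrent} if it is contained in its $\omega$-limit set and is neither a singularity nor periodic.

\begin{defi}[Spectral distance]
Let $\sigma$ be a singularity of a smooth field $X$ with simple eigenvalues $\lambda_0,\dots,\lambda_m$, where $\lambda_0>0$ and the others have negative real part. For $Y$ that is $C^1$-close to $X$, let $\lambda_j(Y)$ be their continuations, and put
\[
\Delta(Y)=\max_j\left|\frac{\lambda_j(Y)}{\lambda_0(Y)}-\frac{\lambda_j}{\lambda_0}\right|.
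\]
\end{defi}

We have $\Delta(Y)\le \mathrm{const}\cdot\|Y-X\|_{C^1}$, and $\Delta(Y)=0$ if $Y=X$ near $\sigma$.

\medskip
\noindent{\bf Theorem A.} {\it Let $0<\alpha\le1$ and $\dim M=3$. There exist $X\in\X^\infty_H(M)$, a non-trivial recurrent point $p$ of $X$, and neighborhoods $V$ of $p$ and $\V$ of $X$ in $\X^{1+\alpha}(M)$, such that no $Y\in\V$ with $Y-X$ supported in $V$ has a periodic trajectory meeting $V$.}

\medskip
\noindent{\bf Theorem B.} {\it For each $0<\alpha\le1$ there is an integer $d$ with the following property. If $\dim M\ge d$, there exist a Kupka--Smale field $X\in\X^\infty_H(M)$ with a singularity $\sigma$ as above, a non-trivial recurrent point $p$, a constant $c>0$, and neighborhoods $V$ of $p$ and $\V$ of $X$ in $\X^{1+\alpha}(M)$, such that for every $Y\in\V$:
\begin{itemize}
\item[(a)] if $\Delta(Y)=0$, then no periodic trajectory of $Y$ meets $V$;
\item[(b)] if $\Delta(Y)>0$, then every periodic trajectory of $Y$ meeting $V$ has period at least $e^{c/\Delta(Y)}$.
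\end{itemize}}

\medskip
\noindent{\bf Theorem C.} {\it Let $Y$ be as in Theorem A or as in Theorem B(a). Then $Y$ has a non-trivial recurrent unstable separatrix $\gamma$ meeting $V$. Every positive semitrajectory starting in $V$ either tends to a singularity or accumulates on $\gamma$.}

\medskip
Thus the recurrence itself persists. In particular, Pugh's General Density Theorem fails in class $C^r$, $r\ge2$, on a non-empty open subset of the space of vector fields having the same $1$-jet as $X$ at $\sigma$.

\section{Preliminaries}

All norms on $\R^m$ are Euclidean, $m\ge2$, and $B$ is the closed unit ball of $\R^{m-1}$. For a map $f$ on a convex set, $[f]$ denotes the $\beta$-H\"older seminorm of $Df$, and
\[
\|f\|=\sup|f|+\sup|Df|+[f].
\]
Fix for the moment two numbers $\theta,q\in(0,1)$.

\begin{defi}[Return system]
A return system of a flow consists of three disjoint cross-sections: $\Sigma$, with coordinates $(x,y)\in[-3/\theta,3/\theta]\times B$, and $\Pi_0,\Pi_1$, with coordinates $\zeta=(z,w)\in\R\times\R^{m-1}$. We require the following.
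\begin{itemize}
\item[(a)] The trajectory starting at $(x,y)\in\Sigma$ tends to a singularity if $x=0$. It goes to a point $L(x,y)$ of $\Pi_0$ if $x<0$, and of $\Pi_1$ if $x>0$.
\item[(b)] The origin of $\Pi_i$ lies on an unstable separatrix $\gamma_i$, and a neighborhood of this origin is carried by the flow into $\Sigma$.
\end{itemize}
We call $L$ the local map, and the two maps in {\rm(b)} the global maps.
\end{defi}

For $n\ge0$ and $0<x\le3$, define the rescaled local maps
\begin{equation}\label{Ln}
L_n(x,y)=(-q)^{-\lfloor n/2\rfloor}L\big((-\theta)^{n-1}x,\,y\big).
\end{equation}
Let $P(x,y)=(-x/\theta,y)$. Let $G_0$ be the global map from $\Pi_0$, and let $G_1$ be the global map from $\Pi_1$ followed by $P$. Wherever it makes sense, put
\begin{equation}\label{Gn}
G_{n+1}(\zeta)=P\circ G_n\circ L_n\circ G_{n-1}(-q\zeta),\qquad n\ge1.
\end{equation}
We write $G_n=(G_n^1,G_n^2)\in\R\times\R^{m-1}$.

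By induction, $G_n$ describes the following arc of trajectory. It leaves $\Pi_{n\bmod 2}$ at $(-q)^{\lfloor n/2\rfloor}\zeta$ and reaches $\Sigma$ at $P^{-n}G_n(\zeta)$. This is its $F_n$-th arrival at $\Sigma$, where $F_0=F_1=1$ and $F_{n+1}=F_n+F_{n-1}$.

We shall prescribe global maps by the usual gluing construction. Suppose that a smooth field is given near a compact region of $\R^{m+1}$ with smooth boundary and connected complement. Take disjoint discs on the boundary through which the flow exits, and equally many through which it enters. Any diffeomorphisms from the former to the latter that are compatible with orientations can be realized as transition maps. Indeed, one joins the discs by disjoint flow boxes, and corrects each transition map by suspending an isotopy. The resulting field can be placed in a chart of $M$ and extended to $M$. By transversality, the new singularities can be taken hyperbolic.

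The next lemma is a version of a theorem of Hartman and Newhouse \cite{Ne}. We include a proof because we need an exponent that is independent of the dimension.

\begin{lem}\label{lin}
For $0<\alpha\le1$ there is $\beta>0$, depending only on $\alpha$, with the following property. Let $X_0(x,\zeta)=(x,-A\zeta)$ on $\R\times\R^m$, where $e^{-sA}$ is $e^{-\nu s}$ times an isometry for all $s$, and $1/2\le\nu\le1$. Let $Y$ be $C^{1+\alpha}$-close to $X_0$ on the ball of radius $4$. Then, on the ball of radius $2$, the flow of $Y$ is conjugate to that of its linear part by an embedding that tends to the identity in $C^{1+\beta}$ as $Y\to X_0$.
\end{lem}

\begin{proof}
Here $o(1)$ refers to $Y\to X_0$. We repeatedly use the following consequence of interpolation. Suppose that
\[
\|u_j\|_{C^1}\le o(1)\,a^j,\qquad \|u_j\|_{C^{1+\gamma}}\le o(1)\,b^j,\qquad a<1.
\]
Then $\sum u_j$ is $o(1)$ in $C^{1+\gamma'}$, with $\gamma'>0$ depending only on $a,b,\gamma$. In each use below, $b$ is an absolute constant by the chain rule, and $a$ depends only on $\gamma$. We lower the exponent $\gamma$, initially $\alpha$, after each use.

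After an affine change of coordinates, the singularity is $0$ and its linear part preserves the two axes $\R\times\{0\}$ and $\{0\}\times\R^m$. Cut off the nonlinear part of $Y$ outside the ball of radius $3$. Write the time-one map as $T=(\Lambda_u,\Lambda_s)+N$, with $N=(N_u,N_s)$. We work on a large fixed ball, and cut off $N$ outside it after each change of coordinates.

Straighten the stable and unstable manifolds, so that $T$ preserves the axes. On the $\zeta$-axis, the map
\[
\zeta+\sum_{j\ge0}\Lambda_s^{-j-1}N_s\circ T^j
\]
linearizes $T$. Its $j$-th term has $C^1$ norm at most $o(1)(e^{-\nu\gamma}+o(1))^j$, since $\Lambda_s$ is almost conformal. Treat the $x$-axis in the same way, using $T^{-1}$. We may now assume that $N$ vanishes on both axes. In particular, $|\partial_xN|\le o(1)|\zeta|^\gamma$.

Write $T^j=(x_j,\zeta_j)$. On our ball,
\[
|\zeta_j|\le C(e^{-\nu}+o(1))^j,\qquad |DT^j|\le(e+o(1))^j,
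\]
\[
|D\zeta_{j+1}|\le(e^{-\nu}+o(1))|D\zeta_j|+o(1)|\zeta_j|^\gamma|DT^j|.
\]
Hence $|D\zeta_j|\le Ce^{(1-\gamma/3)j}$. So the $j$-th term of
\[
H_u=x+\sum_{j\ge0}\Lambda_u^{-j-1}N_u\circ T^j
\]
has $C^1$ norm at most $o(1)e^{-\gamma j/4}$, and $H_u\circ T=\Lambda_uH_u$. The same argument for $T^{-1}$ gives $H_s$ close to $\zeta$ with $H_s\circ T=\Lambda_sH_s$.

Return to the original coordinates, and let $H$ be the linearization of $T$ just obtained. If $Y_s$ is the flow and $Y_s^0$ is the flow of its linear part, then $\int_0^1Y^0_{-s}\circ H\circ Y_s\,ds$ conjugates the two flows.
\end{proof}

\section{A Self-Similar Model}

From now on $\beta\in(0,1)$ is fixed and $\theta$ is small. The letter $C$ denotes constants independent of $\theta$ and $m$. Put
\begin{equation}\label{par}
q=\frac{2\theta^2}{1+3\theta^2},\qquad \kappa=\frac{1-3\theta^2}{2}+8\theta^2q .
\end{equation}
These values are chosen so that
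\begin{equation}\label{id}
\frac{q}{\theta^2}-2=-3q,\qquad 3\theta+\frac{\kappa}{\theta}-\frac{\theta}{q}=8\theta q .
\end{equation}
Let $I=[-1,2]$, $J_0=[-\frac1{10},\frac1{10}]$ and $J_1=[\frac9{10},\frac{11}{10}]$.

Choose a smooth function $\rho_0:\R\to\R$ with $\rho_0(1)=0$ and $-3\le\rho_0'\le-\frac12$, whose derivatives of orders $2$ to $4$ are bounded by $C$, and such that
\begin{equation}\label{rho}
\frac1{\rho_0'(t)}=
\begin{cases}
-\kappa-21\,\theta q^2\,t, & t\in J_0,\\
-1-13\,\theta q^2\,(t-1), & t\in J_1 .
\end{cases}
\end{equation}
Let $\rho_1(t)=1-t$. The index $n$ in $\rho_n$, and in the objects $R_n,Q_n,\psi_n,D_n,h_n$ defined below, is read modulo $2$.

The diffeomorphism $R_n=1+q\rho_n$ of $\R$ is a contraction. Its fixed point is $1$, with multiplier $-q$. Let $Q_n=R_n^{-1}$, and let $\psi_n$ be the smooth linearizing diffeomorphism:
\begin{equation}\label{psi}
\psi_n(-qz)=R_n(\psi_n(z)),\qquad\psi_n(0)=1,\qquad\psi_n'(0)=-1 .
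\end{equation}
Explicitly,
\[
(\psi_n^{-1})'=\rho_n'\prod_{j\ge1}(-\rho_n'\circ R_n^j).
\]
So $\psi_n^{-1}=\rho_n+O(q)$ in $C^3$ on bounded intervals. Put $D_n=\psi_n^{-1}(I)\times B$. This set is convex and contains $-qD_n$.

\begin{lem}\label{tape}
There are smooth functions $h_n:(0,\infty)\to\R$ such that:
\begin{itemize}
\item[(a)] $h_n(\theta^2x)=-q\,h_n(x)$;
\item[(b)] on $[\theta,1/\theta]$, the function $h_n$ is non-negative and vanishes outside $[\frac12,2]$;
\item[(c)] $\psi_n(h_n(x))=-\theta\,Q_{n-1}(x)$ for $x\in R_{n-1}([-2,3])$;
\item[(d)] $\psi_n(h_n(x))\in[-\frac12,\frac32]$ for $0<x\le3$, and $|h_n(x)|\le Cq$ for $0<x\le3\theta$.
\end{itemize}
\end{lem}

\begin{proof}
Take a smooth $\chi:\R\to[0,1]$ that equals $1$ on $R_{n-1}([-2,3])$ and is supported in $R_{n-1}([-3,4])$. On $[\theta,1/\theta]$ set
\[
h_n=\chi\cdot\psi_n^{-1}(-\theta Q_{n-1}),
\]
and extend it by (a). On $[\theta,1/\theta]$ we have $0\le h_n\le\psi_n^{-1}(-4\theta)\le C$, because $\psi_n^{-1}$ is decreasing and vanishes at $1$. All the claims follow.
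\end{proof}

By (\ref{psi}) and (c), the maps $L_n=(h_n(x),0)$ and $G_n=(\psi_n(z),0)$ solve the recursion (\ref{Gn}) on $D_n$. We now show that this solution is stable.

\section{Stability of the Renormalization}

\begin{defi}
Let $\varepsilon>0$ and $1\le N\le\infty$. A return system is $(\varepsilon,N)$-admissible if:
\begin{itemize}
\item[(a)] for $n=0,1$, the map $G_n$ is defined on $D_n$ and $\|G_n-(\psi_n(z),0)\|\le\varepsilon$;
\item[(b)] for all $n\le N$, the map $L_n-(h_n(x),0)$ is bounded by $\varepsilon$ on $(0,3]\times B$, and has $C^2$ norm at most $\varepsilon$ on $[\frac12,2]\times B$.
\end{itemize}
\end{defi}

On $D_n$ we also use the coordinates $(t,w)\in I\times B$, where $t=\psi_n(z)$. Define the error $E_n$ by
\[
G_n^1=t+E_n(t,w).
\]
The dependence on the transverse variables is measured, in the coordinates $(z,w)$, by
\[
g_n=\|DG^2_n\|_{C^\beta},\qquad r_n=\frac{\partial_wG^1_n}{\partial_zG^1_n}.
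\]
The letter $K$ denotes constants that may depend on $\theta$, but not on $n,m,\delta,\varepsilon$.

\begin{lem}\label{step}
Let $\theta$ be small, let $\delta$ be small in terms of $\theta$, and let $\varepsilon\le\delta$. Consider an $(\varepsilon,N)$-admissible system and $1\le n\le N$. Suppose that
\[
\|E_{n-1}\|_{J_1\times B}\le\delta,\qquad \|E_n\|_{J_0\times B}\le\delta,\qquad \|G^2_{n-1}\|,\ \|G_n^2\|\le2\varepsilon,
\]
and that $\|r_{n-1}\|_{C^\beta}\le1$. Then $G_{n+1}$ is defined on $D_{n+1}$, and on $I\times B$ we have
\begin{equation}\label{rec}
E_{n+1}(t,w)=\frac{E_{n-1}(R_{n-1}(t),-qw)}{q\,\rho_{n-1}'(t)}-\frac{E_n(-\theta t,0)}{\theta}+\mathcal E(t,w),
\end{equation}
where
\[
\|\mathcal E\|_{C^1}\le K(\delta^{1+\beta}+\varepsilon),\qquad
[\mathcal E]\le5\theta^\beta[E_n]_{J_0\times B}+K(\delta^{1+\beta}+\varepsilon).
\]
Moreover,
\begin{equation}\label{trans}
\sup|G^2_{n+1}|\le\sup|G^2_n|,\qquad g_{n+1}\le\tfrac12g_n,\qquad
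\|r_{n+1}\|_{C^\beta}\le\|r_{n-1}\|_{C^\beta}+Kg_{n-1}.
\end{equation}
\end{lem}

\begin{proof}
By (\ref{psi}), the map $\zeta\mapsto-q\zeta$ becomes $S(t,w)=(R_{n-1}(t),-qw)$. It takes values in $J_1\times B$. Put
\[
f=Q_{n-1}\circ G^1_{n-1}\circ S-t .
\]
Taylor's formula gives, in $C^{1+\beta}$,
\[
f=\frac{E_{n-1}\circ S}{q\rho'_{n-1}}+O(K\delta^2).
\]
In particular, $t+f\in[-2,3]$.

Write $\Theta=L_n\circ G_{n-1}\circ S$ in the coordinates $(t,w)$ of $D_n$. By Lemma \ref{tape}(c) and admissibility,
\[
\Theta=(-\theta(t+f),0)+O(K\varepsilon)\quad\text{in }C^{1+\beta}.
\]
So $\Theta$ takes values in $J_0\times B$ and $G_{n+1}$ is defined. Also
\[
E_{n+1}=f-\theta^{-1}E_n\circ\Theta+O(K\varepsilon).
\]

Let $\Theta_0=(-\theta t,0)$. Then $\|\Theta-\Theta_0\|\le K\delta$, and we may assume that $|D\Theta|\le2\theta$. The difference $E_n\circ\Theta-E_n\circ\Theta_0$ therefore has $C^1$ norm at most $K\delta^{1+\beta}$. For its seminorm we estimate the two terms separately, using
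\[
[E_n\circ\Theta]\le[E_n]\,\sup|D\Theta|^{1+\beta}+\sup|DE_n|\,[\Theta].
\]
This gives the bound $5\theta^{1+\beta}[E_n]_{J_0\times B}+K\delta^2$, and proves (\ref{rec}).

We have $G^2_{n+1}=G^2_n\circ\Theta$, and $\|D\Theta\|_{C^\beta}\le C\theta$ in the coordinates $(z,w)$ as well. This proves the first two inequalities of (\ref{trans}).

Finally, $G^1_{n+1}(\zeta)=\Phi(G_{n-1}(-q\zeta))$, where $\Phi=-\theta^{-1}G^1_n\circ L_n$. On the relevant domain, $\Phi$ is $C^{1+\beta}$-close to $Q_{n-1}(x)$. Hence $u=(\partial_y\Phi/\partial_x\Phi)\circ G_{n-1}$ has $C^\beta$ norm at most $K$ on $-qD_{n-1}$. The chain rule gives
\[
r_{n+1}(\zeta)=\frac{\partial_wG^1_{n-1}+u\,\partial_wG^2_{n-1}}{\partial_zG^1_{n-1}+u\,\partial_zG^2_{n-1}}\,(-q\zeta).
\]
This differs from $r_{n-1}(-q\zeta)$ by at most $Kg_{n-1}$ in $C^\beta$. Composition with $\zeta\mapsto-q\zeta$ does not increase the $C^\beta$ norm.
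\end{proof}

\begin{pro}\label{stab}
If $\theta$ is small enough in terms of $\beta$, there is $\varepsilon>0$ such that the following holds for every $m$ and every $(\varepsilon,N)$-admissible system. For all $n\le N$, the map $G_n$ is defined on $D_n$, takes values in $\R\times B$, and satisfies $|E_n|\le\frac1{10}$.
\end{pro}

\begin{proof}
We advance two steps at a time. Let $U$ be the restriction of $E_{2j}$ to $J_1\times B$, and let $W=E_{2j+1}$ on $I\times B$. Put
\begin{gather*}
a_0=U(1,0),\quad a_1=\partial_tU(1,0),\quad b_0=W(0,0),\quad b_1=\partial_tW(0,0),\\
\xi=(qb_0+\theta a_0,\ \theta qa_0,\ b_1,\ a_1)\in\R^4,\qquad \mu=[U]+[W].
\end{gather*}
The same quantities with $j+1$ in place of $j$ carry a superscript $+$.

We shall keep $|\xi|+\mu\le C\delta$, where $\varepsilon\ll\delta\ll1$. As long as this holds, the transverse estimates take care of themselves. Indeed, (\ref{trans}) gives
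\[
\sup|G_n^2|\le\varepsilon,\qquad g_n\le2^{1-n}\varepsilon,\qquad \|r_n\|_{C^\beta}\le K\varepsilon .
\]
Thus $|\partial_wU|,|\partial_wW|\le K\varepsilon$, and so $\|U\|,\|W\|\le K\delta$. Lemma \ref{step} then applies with $K\delta$ in place of $\delta$, first to $n=2j+1$ and next to $n=2j+2$. Below, $\eta$ stands for any term bounded by $K(\delta^{1+\beta}+\varepsilon)$.

\smallskip
\noindent\emph{The even step.} In the $C^{1+\beta}$ norm on $I\times B$, Taylor's formula gives
\begin{align*}
W(-\theta t,0)&=b_0-\theta b_1t+O(\theta^{1+\beta}\mu),\\
U(R_0(t),-qw)&=a_0+qa_1\rho_0(t)+O(q^{1+\beta}\mu)+\eta .
\end{align*}
By (\ref{rec}), in the same norm,
\begin{equation}\label{even}
E_{2j+2}=-\frac{b_0}{\theta}+b_1t+\frac{a_0/q+a_1\rho_0(t)}{\rho_0'(t)}+O(\theta^\beta\mu)+\eta .
\end{equation}
On $J_0$ and on $J_1$, the function $1/\rho_0'$ is affine and $(\rho_0/\rho_0')''=O(\theta q^2)$. Hence
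\begin{equation}\label{semi}
[E_{2j+2}]_{J_i\times B}\le C\theta^\beta(\mu+|a_1|)+\eta,\qquad i=0,1 .
\end{equation}

We now evaluate (\ref{even}) at $t=1$ and $t=0$, using (\ref{rho}). Write $\equiv$ for equality up to $O(\mu+\theta|\xi|)+\eta$. We get
\begin{align*}
\theta a_0^+&\equiv-b_0-\frac{\theta}{q}a_0, &
a_1^+&\equiv b_1+a_1-13\xi_2,\\
\frac q\theta E_{2j+2}(0,0)&\equiv-\frac q{\theta^2}b_0-\frac\kappa\theta a_0, &
\partial_tE_{2j+2}(0,0)&\equiv b_1+a_1-21\xi_2 .
\end{align*}

\smallskip
\noindent\emph{The odd step.} Since $\rho_1(t)=1-t$, formula (\ref{rec}) reads
\[
E_{2j+3}(t,w)=-\frac{W(1+q(1-t),-qw)}{q}-\frac{E_{2j+2}(-\theta t,0)}{\theta}+\mathcal E .
\]
We have $W(1+q,0)\equiv b_0+b_1$ and $\partial_tW(1+q,0)\equiv b_1$. Therefore
\[
qb_0^+\equiv\Big(\frac q{\theta^2}-1\Big)b_0+\frac\kappa\theta a_0-b_1,\qquad
b_1^+\equiv2b_1+a_1-21\xi_2 .
\]
The same formula, together with (\ref{semi}), gives
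\begin{equation}\label{mu}
\mu^+\le C\theta^\beta(\mu+|\xi|)+\eta .
\end{equation}

\smallskip
\noindent\emph{The cancellation.} By (\ref{id}) and the identity $qb_0=\xi_1-\theta a_0$,
\begin{align*}
\xi_1^+&\equiv\Big(\frac q{\theta^2}-2\Big)b_0+\Big(\frac\kappa\theta-\frac\theta q\Big)a_0-b_1\\
&=-3\xi_1+\Big(3\theta+\frac\kappa\theta-\frac\theta q\Big)a_0-b_1
=-3\xi_1+8\xi_2-\xi_3 .
\end{align*}
Also $\xi_2^+=q\cdot\theta a_0^+\equiv-\xi_1$. Thus
\begin{equation}\label{xi}
\xi^+\equiv\mathsf M\xi,\qquad
\mathsf M=\begin{pmatrix}-3&8&-1&0\\-1&0&0&0\\0&-21&2&1\\0&-13&1&1\end{pmatrix}.
\end{equation}
The matrix $\mathsf M$ is nilpotent. Indeed, it acts by
\[
(1,0,0,0)\mapsto(-3,-1,0,0)\mapsto(1,3,21,13)\mapsto(0,-1,-8,-5)\mapsto0,
\]
and the four nonzero vectors form a basis.

Choose a norm $|\cdot|_*$ on $\R^4$ in which $\mathsf M$ has norm at most $\frac18$. Put $\mathcal N=|\xi|_*+C_0\mu$. Take $C_0$ large, independently of $\theta$, and then $\theta$ small. By (\ref{mu}) and (\ref{xi}),
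\[
\mathcal N^+\le\tfrac14\mathcal N+K(\delta^{1+\beta}+\varepsilon).
\]
Now fix $\delta$ with $K\delta^\beta\le\frac14$, and then $\varepsilon$ with $K\varepsilon\le\delta/4$. Initially $\mathcal N\le K\varepsilon\le\delta$, and the inequality $\mathcal N\le\delta$ reproduces itself.

Finally, (\ref{rec}) bounds $\|E_n\|$ by $K\delta$ on all of $I\times B$. This is at most $\frac1{10}$ if $\delta$ is small.
\end{proof}

We fix $\theta$ and $\varepsilon$ as in Proposition \ref{stab}, with $\varepsilon\le q$. An \emph{$n$-point} is a point of $\Sigma$ of the form $P^{-n}G_n(\zeta)$, with $\zeta\in D_n$.

\begin{pro}\label{trap}
Consider an $(\varepsilon,N)$-admissible system, and a trajectory $\gamma$ that passes through a $0$-point and does not tend to a singularity. Then:
\begin{itemize}
\item[(a)] for each $n\le N$, the trajectory $\gamma$ contains one of the arcs described by $G_n$, ending at an $n$-point;
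\item[(b)] if $\gamma$ is periodic, then $N<\infty$, and $\gamma$ meets $\Sigma$ in at least $F_N$ points.
\end{itemize}
\end{pro}

\begin{proof}
(a) Let $n<N$, and let $P^{-n}(x,y)$ be an $n$-point of $\gamma$. Then $0<|x|\le3$.

If $x>0$, then $L_{n+1}(x,y)\in D_{n+1}$, by Lemma \ref{tape}(d) and admissibility. So $\gamma$ continues along an arc described by $G_{n+1}$.

If $x<0$, then the same point of $\Sigma$ is $P^{-(n-1)}(-\theta x,y)$, with $0<-\theta x\le3\theta$. By Lemma \ref{tape}(d), the point $L_n(-\theta x,y)$ lies in $D_n$ and its $t$-coordinate is in $J_1$. So $\gamma$ reaches another $n$-point, this time with $x\ge\frac45$, and the first case applies.

(b) An $n$-point satisfies $|x|\le3\theta^n$ in the coordinates of $\Sigma$. On the other hand, the intermediate point $G_{n-1}(-q\zeta)$ in (\ref{Gn}) has first coordinate at least $\frac45$. By induction, all earlier arrivals at $\Sigma$ along an arc described by $G_n$ satisfy $|x|\ge\frac45\theta^{n-2}$. So the endpoint of the arc differs from the preceding $F_n-1$ arrivals. It follows that a periodic $\gamma$ meets $\Sigma$ at least $F_n$ times, for every $n\le N$.
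\end{proof}

\section{Non-Closing Results}

It remains to realize admissible systems by flows. Define $\nu\in[\frac12,1]$ and $\omega>0$ by
\[
\theta^{2\nu}=q,\qquad\omega\log\theta^{-2}=\pi .
\]
By Lemma \ref{tape}(a), $x^{-\nu}h_n(x)$ is a smooth function of $\varphi=\omega\log x$ that changes sign when $\varphi$ increases by $\pi$.

In both constructions the local map satisfies $L(\theta^4x,y)=q^2L(x,y)$. Rescaling the coordinates accordingly, we may make the $x$-range of $\Sigma$ and the sets $D_i\subset\Pi_i$ as small as we wish in the phase space.

Once the local map has been built, we glue in the global maps given by
\begin{equation}\label{glob}
G_i(z,w)=\Big(\psi_i(z),\ \frac{\varepsilon}{20}\big(O_iw+(-1)^i\,2e_1\big)\Big),\qquad i=0,1,
\end{equation}
on neighborhoods of $D_i$. Here $e_1$ is a unit vector, and $O_i$ is an isometry chosen to respect orientations. The two global maps are embeddings with disjoint images. They satisfy condition (a) of admissibility with $\varepsilon/2$ in place of $\varepsilon$.

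We take $p\in\gamma_0$ in the interior of the flow box attached to $\Pi_0$, and a small neighborhood $V$ of $p$. For every $Y$ close to $X$, each trajectory meeting $V$ then passes through a $0$-point, and the continuation of $\gamma_0$ meets $V$. The recurrence of $p$ is established in the proof of Theorem C.

\medskip
\noindent{\bf Theorem A.} {\it The Localized $C^{1+\alpha}$ Closing Lemma fails on every closed $3$-manifold, at a non-trivial recurrent point of a field in $\X_H^\infty(M)$.}

\begin{proof}
Take $\beta=\alpha/2$ and $m=2$. We use three linear saddles, with a real coordinate $x$ or $u$ and a complex coordinate $v$:
\[
\sigma_0:\ \dot x=x,\ \dot v=-v;\qquad
\sigma_1:\ \dot u=-\nu u,\ \dot v=(1-i\omega)v;\qquad
\sigma_2:\ \dot u=u,\ \dot v=-v .
\]
Their transition maps are as follows.
\begin{itemize}
\item Near $\sigma_0$, the point $(x,e^{iy})$ reaches $|x|=1$ at $v=|x|e^{iy}$.
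\item Near $\sigma_1$, the point $(1,v)$ reaches $|v|=1$ at height $u=|v|^\nu$ and angle $\varphi=\arg v+\omega\log|v|$.
\item Near $\sigma_2$, the point $(u,e^{i\varphi})$ with $u>0$ reaches $u=1$ at $v=ue^{i\varphi}$.
\end{itemize}

Let $g$ be a positive smooth $\pi$-periodic function. Join the exit annulus of $\sigma_1$ to the entrance annulus of $\sigma_2$ by a flow box with transition map $(\varphi,u)\mapsto(\varphi,g(\varphi)u)$. This defines a smooth field near the invariant sphere formed by $W^u(\sigma_1)$ and $W^s(\sigma_2)$. Embed it in $\R^3$ with the side $u>0$ outside, and extend it inside with hyperbolic singularities.

Take one copy of $\sigma_0$ and two such spheres, with functions $g_0$ and $g_1$. Join the exit disc $x=-1$ of $\sigma_0$ to the entrance disc $u=1$ of the first sphere by the identity in $v$. Join the exit disc $x=1$ to the second sphere in the same way. Orientations can be matched by replacing a sphere with its mirror image.

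Let $\Sigma$ be a piece of the cylinder $|v|=1$ of $\sigma_0$, and let $\Pi_0,\Pi_1$ be the exit discs of the two copies of $\sigma_2$. The local map to $\Pi_i$ is
\[
(x,y)\longmapsto|x|^\nu g_i(\varphi)e^{i\varphi},\qquad\varphi=y+\omega\log|x| .
\]

For small $\varepsilon'>0$ and $i=0,1$, consider
\[
k_i(x)=\frac{h_i(x)}{\cos(\omega\log x)}+\varepsilon'x^\nu .
\]
By Lemma \ref{tape}(a) and (b), this function is smooth and positive, and $k_i(\theta^2x)=qk_i(x)$. Hence we can choose $g_i$, and rotate the coordinate $v$ on $\Pi_i$, so that
\[
L_n(x,0)=k_i(x)e^{i\omega\log x}\quad\text{for all $n$ congruent to the index of $k_i$ modulo $2$}.
\]
The real part of this expression is $h_n(x)+\varepsilon'x^\nu\cos(\omega\log x)$.

Take $z=\operatorname{Re}v$ and $w=\varepsilon''\operatorname{Im}v$ as coordinates on the exit discs. Rescale $y$ so that $B$ corresponds to an arc of length $\varepsilon''$. If $\varepsilon'$ and then $\varepsilon''$ are small, condition (b) of admissibility holds for all $n$. Glue in the maps (\ref{glob}) and extend the field to $X\in\X^\infty_H(M)$.

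A perturbation supported in $V$ does not change the local map. If it is $C^{1+\alpha}$-small, it changes the global maps by less than $\varepsilon/2$ in $C^{1+\beta}$. The perturbed system is therefore $(\varepsilon,\infty)$-admissible. By Proposition \ref{trap}(b), no periodic trajectory meets $V$.
\end{proof}

\medskip
\noindent{\bf Theorem B.} {\it In every sufficiently high dimension there is a Kupka--Smale field with a non-trivial recurrent point near which any $C^{1+\alpha}$-close field $Y$ has no periodic trajectory if $\Delta(Y)=0$, and none of period less than $e^{c/\Delta(Y)}$ otherwise.}

\begin{proof}
Let $\beta$ be half of the exponent given by Lemma \ref{lin}. This fixes $\theta$, $\varepsilon$ and $h_n$, independently of the dimension.

\smallskip
\noindent\emph{Construction.} Let $\dim M=m+1$ and $l=\lfloor m/2\rfloor$. Identify $\R^m$ with $\C^l$ if $m$ is even, and with $\C^l\times\R$ if $m$ is odd. Let $A$ be diagonal, with entries
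\[
\nu+i(2j-1)\omega,\qquad1\le j\le l,
\]
and with entry $\nu$ on the real factor, if there is one. Then $\theta^{2A}=-q\cdot\mathrm{Id}$ on $\C^l$.

On the ball of radius $4$ let $X(x,v)=(x,-Av)$, and let $\sigma$ be the origin. Its eigenvalues are simple. Fix a unit vector $e\in\R^m$ with nonzero components in all the complex factors. Let $y\mapsto e(y)$ be a chart of the unit sphere with $e(0)=e$. Take
\[
\Sigma=\{(x,e(y))\},\qquad \Pi_0\subset\{x=-1\},\qquad \Pi_1\subset\{x=1\}.
\]
The local map is $(x,y)\mapsto|x|^Ae(y)$.

Let $\ell$ range over the real linear forms on $\C^l$. The functions $x^{-\nu}\ell(x^Ae)$ are then exactly the real trigonometric polynomials in $\omega\log x$ with odd frequencies at most $2l-1$. By Fourier approximation, for all large $l$ there are nonzero forms $\ell_0,\ell_1$ for which
\[
x^{-\nu}\ell_0\big((x/\theta)^Ae\big)\qquad\text{and}\qquad x^{-\nu}\ell_1(x^Ae)
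\]
approximate $x^{-\nu}h_0(x)$ and $x^{-\nu}h_1(x)$ as closely as we wish, in the $C^2$ norm of the variable $\log x$. This determines $d$.

On $\Pi_i$ take $z=\ell_i(v)$, and complete it to a linear coordinate system by very small linear forms $w$. Rescale $y$ so that $e(B)$ is a very small neighborhood of $e$. Then condition (b) of admissibility holds for all $n$, with $\varepsilon/2$ in place of $\varepsilon$. Glue in the maps (\ref{glob}) and extend $X$ to $M$.

\smallskip
\noindent\emph{Perturbation.} Let $Y$ be $C^{1+\alpha}$-close to $X$, and write $\Delta=\Delta(Y)$. Dividing $Y$ by $\lambda_0(Y)$ changes periods by a factor close to $1$, so we may assume that $\lambda_0(Y)=1$.

Apply Lemma \ref{lin}, followed by a linear change of coordinates close to the identity. In the new coordinates, $Y$ generates the flow of $(x,-A_Yv)$ near $\sigma$. Here $A_Y$ is diagonal and $|A_Y-A|\le\Delta$. Define the three sections by the same formulas in these coordinates. The global maps of $Y$ are bounded in $C^{1+2\beta}$, and tend uniformly to those of $X$ as $Y\to X$. So they converge in $C^{1+\beta}$, and condition (a) of admissibility holds on a neighborhood $\V$ of $X$.

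The local map of $Y$ is $|x|^{A_Y-A}|x|^Ae(y)$. We have
\[
\big||x|^{A_Y-A}-\mathrm{Id}\big|\le e^{\Delta|\log|x||}-1,
\]
and the rescaled maps $L_n$ of $X$ are $O(x^\nu)$, uniformly in $n$. Suppose that $\Delta$ is small and $(n+1)\Delta\le1$. Then the maps $L_n$ of $Y$ and of $X$ differ by at most $K'(n+1)\Delta$ in both norms of condition (b), where $K'$ depends only on $X$.

If $\Delta=0$, the system of $Y$ is therefore $(\varepsilon,\infty)$-admissible, and Proposition \ref{trap}(b) gives (a).

If $\Delta>0$, it is $(\varepsilon,N)$-admissible with $N=\lfloor c'/\Delta\rfloor$, for a fixed $c'>0$. A periodic trajectory meeting $V$ then crosses $\Sigma$ at least $F_N\ge2^{(N-1)/2}$ times. The time between two crossings is bounded below. This gives (b), after shrinking $\V$.

\smallskip
\noindent\emph{The Kupka--Smale property.} The perturbations in the proof of the Kupka--Smale theorem \cite[Chapter 3]{PM} can be supported away from a given hyperbolic singularity. So $\V$ contains a smooth Kupka--Smale field with the same $1$-jet as $X$ at $\sigma$. Replace $X$ by this field, and $p$ by a point of $V$ on its separatrix $\gamma_0$. The function $\Delta$ is unchanged.
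\end{proof}

\medskip
\noindent{\bf Theorem C.} {\it For the fields $Y$ of Theorems A and B(a), the separatrix $\gamma_0$ is non-trivial recurrent. Every positive semitrajectory starting in $V$ either tends to a singularity or accumulates on $\gamma_0$.}

\begin{proof}
In both cases the return system of $Y$ is $(\varepsilon,\infty)$-admissible. By Proposition \ref{stab}, the point $P^{-n}G_n(0)$ exists for every $n$, and it lies on $\gamma_{n\bmod2}$. Its $x$-coordinate is $(-\theta)^n$ times a number in $[\frac9{10},\frac{11}{10}]$.

Since $F_n\to\infty$, neither separatrix tends to a singularity. The separatrix $\gamma_0$ crosses $\Sigma$ at points with $x>0$ and $x\to0$. Since $L(x,y)\to0$ as $x\to0$, we get $\gamma_1\subset\omega(\gamma_0)$. Likewise $\gamma_0\subset\omega(\gamma_1)$. Limit sets are closed and invariant, so $\gamma_0\subset\omega(\gamma_0)$. A separatrix is neither singular nor periodic, so $\gamma_0$ is non-trivial recurrent.

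Now take a positive semitrajectory starting in $V$ that does not tend to a singularity. By Proposition \ref{trap}(a), it contains $n$-points for every $n$. It therefore accumulates on $\gamma_0$ or on $\gamma_1$, and hence on both.
\end{proof}

\end{document}
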